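\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{setting}[thm]{Setting}
\newtheorem{construction}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Km}{K^{\mathrm{mer}}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\tpi}{2\pi\sqrt{-1}}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\Spec}{Spec}
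\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[Non-archimedean periods and integrality of mirror maps]{Non-archimedean periods, canonical coordinates,\\ and integrality of mirror maps\\ for Calabi-Yau degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kontsevich and Soibelman attached a $K$-affine structure to a non-archimedean Strominger-Yau-Zaslow (SYZ) fibration of a degenerating Calabi-Yau (CY) manifold, and conjectured that its periods are canonical coordinates in the sense of Hodge theory. We prove this conjecture in every dimension, for compact and non-compact CY manifolds alike.

We then show that, at a toric point of a projective CY model over a ring $R\subset\C$, the volume form is a constant multiple of $d\log z_1\wedge\dots\wedge d\log z_n$ in formal coordinates defined over $R$. No prime is inverted, and the model may be very singular elsewhere. From these results we deduce the integrality, at every prime, of
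\begin{itemize}
\item[(1)] the canonical coordinates given by the SYZ fibration of a minimal model which is semistable along its curve strata, and
\item[(2)] the canonical coordinates given by tropical cycles on an arbitrary polarized toric degeneration, which need not be a complete intersection.
\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}

\subsection{SYZ fibrations and canonical coordinates}
The Strominger-Yau-Zaslow (SYZ) conjecture \cite{SYZ} predicts that a Calabi-Yau (CY) manifold near a large complex structure limit is fibered by tori, and that its mirror can be assembled from pieces of algebraic tori. The older form of mirror symmetry starts instead from period integrals. Let $X_t$ be a degenerating family of $n$-dimensional CY manifolds with volume form $\Omega$ and vanishing torus $T$. If $\gamma$ is an integral $n$-cycle which is monodromy invariant modulo $T$, then
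\begin{equation}\label{eqn:canonical}
q_\gamma:=\exp\left(\tpi\,\frac{\int_\gamma\Omega}{\int_T\Omega}\right)
\end{equation}
is a single-valued function of $t$, called a {\em canonical coordinate} \cite{Morrison}. The expansions of canonical coordinates in $t$ make up the {\em mirror map}. There are two basic questions about these series. How can they be read off from the torus fibration? And why are their coefficients integers?

For families produced by the SYZ construction, the first question is the subject of a conjecture of Gross and Siebert \cite[Conjecture 0.2]{GS11}. Chan, Cho, Lau and Tseng \cite{CCLT} answered it for toric CY orbifolds. They showed that the inverse mirror map is a generating function of orbi-disk invariants, and expressed the K\"ahler parameters as periods over cycles with complex coefficients. Ruddat and Siebert \cite{RS} computed the periods over integral cycles for all families constructed from wall structures. In both cases the family is glued from tori by volume-preserving maps, so that $\Omega$ is the standard form in every chart.

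The purpose of this paper is to treat the two questions for a family which is given algebraically, with no such presentation.

\subsection{Non-archimedean periods}
Put $K=\C((t))$ and let $X^\an$ be the Berkovich space of the family over $K$. A non-archimedean SYZ fibration is, away from its discriminant, an {\em affinoid torus fibration} $\rho:Y\to B$ of an open subset $Y\subset X^\an$. Let $\MM$ be the local system of integral cotangent vectors of $B$. Classes in $H_1(B,\MM)$ are called {\em tropical cycles}.

Kontsevich and Soibelman \cite[\S 7]{KS} used the volume form to define a {\em $K$-affine structure} on $B$, which is an extension of $\MM$ by $K^\times$. Its monodromy is the {\em non-archimedean period map}
$$\cP:H_1(B,\MM)\to K^\times .$$
On the other hand, a tropical cycle $\xi$ lifts to a class $J_t(\xi)\in H_n(X_t;\Z)/\Z[T]$. They conjectured \cite[Conjecture 10]{KS} that the two resulting notions of period agree. We prove this conjecture.

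\begin{thm}[See Theorem \ref{thm:KS}]\label{thm:KS_intro}
Let $(X,\Omega)$ and $\rho:Y\to B$ be as in Setting \ref{setting:fibration}. For every $\xi\in H_1(B,\MM)$ the Laurent series $\cP(\xi)$ converges near $t=0$, and
$$\cP(\xi)=q_{J_t(\xi)}.$$
\end{thm}

\begin{remark}
\hfill
\begin{enumerate}
\item
By Nicaise-Xu-Yu \cite{NXY}, every projective maximally degenerate CY manifold has such a fibration after a finite base change. Theorem \ref{thm:KS_intro} also allows non-compact $X$, and it does not require the fibration to come from a model.
\item
In \cite{KS} the torus bundle in $X_t$ which defines $J_t$ is described through the conjectural comparison with the metric collapse. We construct it unconditionally from the charts of $\rho$ (Section \ref{sec:lifting}).
\item
The first case of the conjecture, that of log CY surfaces, was proved by Karwa and Lai \cite{KL}. The formula of \cite{RS} is the model for our computation.
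\end{enumerate}
\end{remark}

\subsection{The volume form over a ring}
The $K$-affine structure is defined through the operation
$$p_\Omega(1+h)=\exp\left(\frac{\int_T\log(1+h)\,\Omega}{\int_T\Omega}\right).$$
For a general local form $\Omega$ this has unbounded denominators. Our second result says that they disappear when $\Omega$ extends to a projective CY model.

\begin{thm}[See Theorem \ref{thm:darboux} and Corollary \ref{cor:pOmega}]\label{thm:darboux_intro}
Let $(\cX,\Omega)$ be a CY model over a Noetherian ring $R\subset\C$, as in Setting \ref{setting:model}, and let $x$ be a toric point of $\cX$. Then there are formal toric coordinates $z_1,\dots,z_n$ at $x$, defined over $R$, in which
$$\Omega=\varpi(t)\,d\log z_1\wedge\dots\wedge d\log z_n,\qquad \varpi\in R[[t]]^\times.$$
In particular $p_\Omega$ preserves series with coefficients in $R$.
\end{thm}

For $n=1$ this is the integrality of the Tate parameter on a degenerating elliptic curve. In general we assume nothing about the reduction of $\cX$ modulo a prime, except that the central fiber stays reduced and connected and that the dualizing sheaf stays trivial. The reason for the theorem is that one toric point forces the Artin-Mazur formal group \cite{AM} of the family to be $\widehat{\mathbb G}_m$. The idea of reading this formal group from expansion coefficients of a volume form goes back to Katz \cite{Katz} and Stienstra \cite{Stienstra}, and the analogy between canonical coordinates and Serre-Tate parameters to Deligne \cite{Deligne}. Our argument uses only local cohomology and the residue theorem.

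\subsection{Applications}
Integrality of mirror maps was conjectured for toric complete intersections by Batyrev and van Straten \cite{BvS}; see \cite{BS} for a recent formulation. Many hypergeometric cases were proved by $p$-adic congruences \cite{LY,Zudilin,KR,Delaygue,BV}, and Greene-Plesser mirrors were treated by homological mirror symmetry, conditionally on foundational results, in \cite{GHHPS}. That paper also records a proposal of Kontsevich to derive integrality from scattering diagrams. For general families, Kontsevich-Schwarz-Vologodsky \cite{KSV} and Vologodsky \cite{Vol} used $p$-adic Hodge theory, which requires good reduction and primes that are large compared with the dimension.

The two results below hold at all primes. For $R=\Z$ they say that the canonical coordinate has integer coefficients and leading coefficient $\pm1$. Families with several parameters are included, since $R$ may contain transcendental elements.

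\subsubsection{Minimal models}
The first application concerns the fibration of \cite{NXY}.

\begin{thm}[See Theorem \ref{thm:minimal}]
Let $\cX$ be a minimal CY model over $R$ which is semistable over $R$ along its one-dimensional strata, as in Setting \ref{setting:minimal}. Then $q_{J_t(\xi)}\in R((t))^\times$ for every tropical cycle $\xi$ on the smooth part of the essential skeleton.
\end{thm}

\subsubsection{Toric degenerations}
The second application concerns toric degenerations in the sense of Gross and Siebert \cite{GS06}. We do not assume that the singularities are simple, or that the family is built from a wall structure or a nef partition.

\begin{thm}[See Theorem \ref{thm:toric}]
Let $\cX$ be a polarized toric degeneration of CY varieties over $R$, as in Setting \ref{setting:toric}. Then $q_{\gamma_\xi}\in R((t))^\times$ for the lift $\gamma_\xi$ of every tropical cycle $\xi$.
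\end{thm}

For the Dwork pencils one obtains the classical mirror map (Section \ref{sec:examples}). For an arbitrary degeneration we do not claim that tropical cycles account for all canonical coordinates. We also prove nothing about instanton numbers.

\subsection{Organization}
Section \ref{sec:prelim} recalls torus charts and $K$-affine structures. In Section \ref{sec:periods} we establish a formula for the period of a cycle built from tori and invertible functions, and deduce Theorem \ref{thm:KS_intro}. Theorem \ref{thm:darboux_intro} is proved in Section \ref{sec:ring}, and the applications are given in Section \ref{sec:integrality}. Appendix \ref{app:convergent} contains the approximation of non-archimedean charts by convergent ones.

\section{Preliminaries on torus charts}\label{sec:prelim}

In this section we fix notation for series on polytopes and review the definition of non-archimedean periods from \cite[\S 7]{KS}. Throughout, $n\geq1$, and $\Km\subset K$ is the field of convergent Laurent series.

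\subsection{Series on polytopes}
A {\em polytope} is an $n$-dimensional compact convex polytope $P\subset\R^n$ with rational vertices. Its interior is denoted by $P^\circ$. The {\em degree} at $u\in\R^n$ of a monomial $t^az^m$, with $(a,m)\in\Z\oplus\Z^n$, is $a+m\cdot u$. Let $S_P$ be the monoid of monomials whose degree is non-negative at all points of $P$. It is finitely generated and normal, and $t$ lies in its interior. Every element other than $1$ has positive degree on $P^\circ$.

For a ring $R$, let $R[[S_P]]$ be the completion of $R[S_P]$ along the monomials different from $1$. They generate an ideal $\fm_P$. Put
$$\cG_P(R):=t^\Z\cdot R[[S_P]]^\times .$$
If $Q\subset P$ then $R[[S_P]]\subset R[[S_Q]]$. Let $\C\{S_P\}\subset\C[[S_P]]$ be the ring of holomorphic germs at the fixed point of the toric variety $\Spec\C[S_P]$. We call the elements of $\C\{S_P\}[1/t]$ {\em convergent}. They define holomorphic functions near the tori
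$$T_{u,t}:=\{|z_j|=|t|^{u_j},\ j=1,\dots,n\},$$
for $u$ in a compact subset of $P^\circ$ and $t\ne0$ small. Convergent elements of $\fm_P$ tend to $0$ on these tori as $t\to0$.

Write $\eta:=d\log z_1\wedge\dots\wedge d\log z_n$. The {\em constant term} $\CT(g)\in K$ of a series $g$, or of the form $g\eta$, is the coefficient of $z^0$. If $g$ is convergent then
\begin{equation}\label{eqn:CT}
\int_{T_{u,t}}g\eta=(\tpi)^n\CT(g).
\end{equation}
A {\em coordinate change over $R$} is an $R[[t]]$-automorphism of $R[[S_P]]$ of the form $z_j\mapsto z_j(1+h_j)$ with $h_j\in\fm_P$.

\begin{lemma}\label{lem:invariance}
A coordinate change $\alpha$ over $\C$ preserves the constant term of $n$-forms.
\end{lemma}
\begin{proof}
Consider forms in the $d\log z_j$ with coefficients in $\C[[S_P]][1/t]$, and treat $t$ as a constant. An $n$-form is exact if and only if its constant term vanishes, because $z^m\eta$ is exact for $m\neq0$. Pull-back preserves exactness. Finally $\alpha^*\eta-\eta$ is exact, since $\alpha^*d\log z_j=d\log z_j+d\log(1+h_j)$.
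\end{proof}

Given a form $\Omega=g\eta$ with $g\in\cG_P(\C)$, we put
$$\langle h\rangle:=\frac{\CT(hg)}{\CT(g)},$$
and define a homomorphism $p_\Omega:\cG_P(\C)\to K^\times$ by
\begin{equation}\label{eqn:pOmega}
p_\Omega\big(c\,t^a(1+h)\big):=c\,t^a\exp\langle\log(1+h)\rangle,\qquad c\in\C^\times,\ h\in\fm_P.
\end{equation}
It is the identity on $K^\times$. By Lemma \ref{lem:invariance}, both operations are independent of the coordinates.

\subsection{Affinoid torus fibrations}
Let $\trop:(\mathbb G_{m,K}^n)^\an\to\R^n$ be given by the valuations of $z_1,\dots,z_n$. A {\em chart} of a continuous map $\rho:Y\to B$, where $Y$ is a $K$-analytic space, is an isomorphism
$$\phi:\trop^{-1}(O)\to\rho^{-1}(O')$$
covering a homeomorphism from a convex open set $O\subset\R^n$ to an open set $O'\subset B$. The map $\rho$ is an {\em affinoid torus fibration} if $B$ is covered by charts.

Every invertible function on $\trop^{-1}(O)$ has the form $c\,t^az^m(1+h)$ with $|h|<1$. We call $m$ its {\em slope}. Two charts differ locally by a substitution
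\begin{equation}\label{eqn:transition}
z_j\mapsto c_jt^{a_j}z^{m_j}(1+h_j),\qquad |h_j|<1,
\end{equation}
where $m_1,\dots,m_n$ is a basis of $\Z^n$. Hence slopes form a local system $\MM$ on $B$. See \cite[\S 4]{KS} and \cite{NXY} for these facts.

\begin{setting}\label{setting:fibration}
Let $X$ be a smooth quasi-projective variety of dimension $n$ over $\Km$, with a nowhere vanishing regular $n$-form $\Omega$. It defines complex manifolds $X_t$ for small $t\neq0$. Let $Y$ be an open subset of the Berkovich space $X^\an$ of $X_K$, and let $\rho:Y\to B$ be an affinoid torus fibration over a connected manifold. We impose the {\em constant norm assumption} of \cite{KS}: in every chart, $\Omega=g\eta$ where $g$ has slope $0$.
\end{setting}

By Lemma \ref{lem:invariance}, the substitution \eqref{eqn:transition} multiplies $\CT(\Omega)\neq0$ by $\det(m_1,\dots,m_n)=\pm1$. We only use charts in which $\CT(\Omega)$ takes one fixed value. This orients $B$ and the tori $T_{u,t}$.

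\subsection{The $K$-affine structure}
Formula \eqref{eqn:pOmega} defines a homomorphism $p_\Omega$ from the sheaf of slope zero sections of $\rho_*\cO_Y^\times$ to the constant sheaf $K^\times$. The {\em $K$-affine structure} is the extension
$$0\to K^\times\to\rho_*\cO_Y^\times/\ker p_\Omega\to\MM\to0.$$
The {\em non-archimedean period map} is its connecting homomorphism
$$\cP:H_1(B,\MM)\to H_0(B,K^\times)=K^\times.$$

We make this explicit. For an edge $e$ and a vertex $v$ of an oriented graph without loops, let $\epsilon(e,v)$ be $1$, $-1$ or $0$ according as $v$ is the head of $e$, its tail, or neither. A class $\xi\in H_1(B,\MM)$ is represented by a finite connected graph $\Gamma\to B$ and sections $m_e$ of $\MM$ along the edges, with $\sum_e\epsilon(e,v)m_e=0$ at each vertex. After subdividing $\Gamma$, we can choose invertible functions $f_e$ of slope $m_e$ over neighborhoods of the edges. Then
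\begin{equation}\label{eqn:NAperiod}
\cP(\xi)=\prod_vp_\Omega(F_v),\qquad F_v:=\prod_ef_e^{\epsilon(e,v)}.
\end{equation}

\section{Periods of tropical cycles}\label{sec:periods}

In this section we compute the periods of a general class of cycles, and then specialize to the lifts of tropical cycles.

\subsection{A period formula}
The computation is a singular chain version of the cap product in Deligne cohomology; cf. \cite{KLM}. All chains are smooth and have integer coefficients. For a $j$-cochain $c$ we use the conventions
\begin{gather*}
[y_0,\dots,y_d]\frown c=c([y_0,\dots,y_j])\,[y_j,\dots,y_d],\\
\partial(\sigma\frown c)=(-1)^j(\partial\sigma\frown c-\sigma\frown\delta c).
\end{gather*}

\begin{construction}\label{construction:cycle}
Let $Z$ be a complex $n$-manifold with a holomorphic $n$-form $\Omega$, and let $\Gamma$ be a finite connected oriented graph without loops. Suppose we are given:
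\begin{enumerate}
\item
complex $n$-manifolds $U_v$ and $U_e$ with holomorphic maps to $Z$, and holomorphic maps $U_v\to U_e$ over $Z$ whenever $v$ is an end of $e$;
\item
$n$-cycles $T_v$ in $U_v$, and $(n+1)$-chains $C_e$ in $U_e$ with $\partial C_e=\sum_v\epsilon(e,v)T_v$;
\item
invertible holomorphic functions $f_e$ on $U_e$, and holomorphic functions $h_v$ on $U_v$, with $\prod_ef_e^{\epsilon(e,v)}=\exp(\tpi\,h_v)$ on $U_v$.
\end{enumerate}
At each point $y\in U_e$ choose a value $\ell_e(y)$ of $(\tpi)^{-1}\log f_e(y)$. No continuity is required. On a simplex $\sigma=[y_0,\dots,y_d]$, let $\ell_{e,\sigma}$ be the continuous branch with value $\ell_e(y_0)$ at $y_0$. Then
$$w_e(\sigma):=\ell_{e,\sigma}(y_1)-\ell_e(y_1)\quad\text{for }\sigma=[y_0,y_1]$$
is an integral $1$-cocycle on $U_e$, representing the class of $(\tpi)^{-1}d\log f_e$. Also $k_v:=\sum_e\epsilon(e,v)\ell_e-h_v$ is an integral $0$-cochain on $U_v$. We define a chain in $Z$ by
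$$\gamma:=-\sum_eC_e\frown w_e-\sum_vT_v\frown k_v .$$
\end{construction}

\begin{lemma}\label{lem:period}
The chain $\gamma$ is a cycle, and $\displaystyle\int_\gamma\Omega=\sum_v\int_{T_v}h_v\Omega$.
\end{lemma}
\begin{proof}
On a simplex $\sigma=[y_0,\dots,y_d]$ in $U_v$ we have
\begin{equation}\label{eqn:branches}
\sum_e\epsilon(e,v)\ell_{e,\sigma}=h_v+k_v(y_0).
\end{equation}
Taking $d=1$ gives $\sum_e\epsilon(e,v)w_e=-\delta k_v$. Hence
$$\partial(T_v\frown k_v)=\sum_e\epsilon(e,v)\,T_v\frown w_e,\qquad
\partial(C_e\frown w_e)=-\sum_v\epsilon(e,v)\,T_v\frown w_e,$$
so $\partial\gamma=0$.

For an $n$-simplex $\sigma$ in $U_e$ put $I_e(\sigma):=\int_\sigma\ell_{e,\sigma}\Omega$. On an $(n+1)$-simplex $\sigma$ the form $\ell_{e,\sigma}\Omega$ is closed, being pulled back from a holomorphic form of top degree. The function $\ell_{e,\sigma}$ restricts to the chosen branch on each face containing $y_0$. On the remaining face it exceeds the chosen branch by $w_e([y_0,y_1])$. Stokes' theorem therefore gives $I_e(\partial\sigma)+\int_{\sigma\frown w_e}\Omega=0$. Summing over the chains $C_e$ and using \eqref{eqn:branches}, we get
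$$-\sum_e\int_{C_e\frown w_e}\Omega=\sum_{v,e}\epsilon(e,v)I_e(T_v)=\sum_v\left(\int_{T_v}h_v\Omega+\int_{T_v\frown k_v}\Omega\right).$$
This is the asserted formula.
\end{proof}

\begin{prop}\label{prop:product}
Suppose that the data of Construction \ref{construction:cycle} are given for every small $t\ne0$, with $Z$ the smooth locus of a fiber $X_t$. Suppose that for each vertex $v$ there are a polytope $Q_v$, a point $u\in Q_v^\circ$, and convergent series $g_v,F_v\in\cG_{Q_v}(\C)$, all independent of $t$, with the following properties: $U_v$ is a neighborhood of $T_v=\pm T_{u,t}$, and on $U_v$
$$\Omega=g_v\eta,\qquad \prod_ef_e^{\epsilon(e,v)}=F_v .$$
Then the series $p_\Omega(F_v)$ converge, and $q_\gamma=\prod_vp_\Omega(F_v)$.
\end{prop}
\begin{proof}
Write $F_v=c\,t^a(1+h)$ with $h\in\fm_{Q_v}$. For small $t$ we have $|h|<1$ near $T_v$, so $\tpi\,h_v$ is the sum of a value of $\log(c\,t^a)$ and the convergent series $\log(1+h)$. By \eqref{eqn:CT},
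$$\exp\left(\tpi\,\frac{\int_{T_v}h_v\Omega}{\int_{T_v}\Omega}\right)=p_\Omega(F_v).$$
All the $T_v$ are homologous in $Z$, so the denominators are all equal to $\int_T\Omega$, where $T$ is any one of them. Now apply Lemma \ref{lem:period}.
\end{proof}

\subsection{Lifting tropical cycles}\label{sec:lifting}
We return to Setting \ref{setting:fibration}. A chart of $\rho$ is given by formal series in $t$, so it cannot be evaluated at a complex number.

\begin{defn}
A chart is {\em convergent on a polytope $P$} if its restriction to $\trop^{-1}(P^\circ)$ is induced by a $\Km$-morphism $\Spec\C\{S_P\}[1/t]\to X$.
\end{defn}

Let $O$ be an open set with compact closure in $P^\circ$. For small $t$, such a chart defines a holomorphic map to $X_t$ from $\bigcup_{u\in O}T_{u,t}$. The coefficient $g$ of $\Omega=g\eta$ is convergent, since $\Omega$ is algebraic. We prove in Appendix \ref{app:convergent} that $B$ is covered by convergent charts, and that the transition maps between them are automatically convergent.

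Represent $\xi\in H_1(B,\MM)$ by a graph $\Gamma$, subdivided so that each edge $e$ lies in a convergent chart $\phi_e$. Choose also a convergent chart $\phi_v$ around each vertex. Let $U_e$ be the union of the tori $T_{u,t}$ over a convex neighborhood of $e$ in the chart $\phi_e$, and define $U_v$ in the same way over a much smaller neighborhood of $v$. For small $t$ the transition maps \eqref{eqn:transition} give holomorphic maps $U_v\to U_e$ over $X_t$. They are homotopy equivalences and respect the orientations of the tori.

Join the $U_e$ by the mapping cylinders of these maps. The resulting space $\mathcal T$ maps to $X_t$ and is homotopy equivalent to a torus bundle over $\Gamma$. Let $T$ be a fiber. Cap product with $[T]$ identifies $\MM=H^1(T;\Z)$ with $H_{n-1}(T;\Z)$, and the Mayer-Vietoris sequence gives
\begin{equation}\label{eqn:MV}
H_n(\mathcal T;\Z)/\Z[T]\cong H_1(\Gamma,\MM).
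\end{equation}
We fix the sign so that an edge $e$ with coefficient $m$ corresponds to $e\times(T\frown m)$. Define $J_t(\xi)\in H_n(X_t;\Z)/\Z[T]$ to be the image of the class corresponding to $\xi$.

Any two systems of convergent charts are related by convergent transition maps, so this class does not depend on the charts. If $\xi$ is the boundary of a $2$-simplex lying in one chart, then its lift lies in a single homotopy torus and is a multiple of $[T]$. Hence $J_t(\xi)$ depends only on the homology class of $\xi$. The construction is continuous over a small punctured disk, so $J_t(\xi)$ is monodromy invariant.

\subsection{The comparison theorem}

\begin{thm}\label{thm:KS}
In Setting \ref{setting:fibration}, the series $\cP(\xi)$ is convergent and equal to $q_{J_t(\xi)}$ for every $\xi\in H_1(B,\MM)$.
\end{thm}
\begin{proof}
Keep the notation of Section \ref{sec:lifting}. Let $f_e$ be the monomial $z^{m_e}$ of the chart $\phi_e$. In the chart $\phi_v$, the product $F_v=\prod_ef_e^{\epsilon(e,v)}$ has slope zero and is convergent on a small polytope $Q_v$, by Proposition \ref{prop:transition}. So it lies in $\cG_{Q_v}(\C)$. Let $T_v$ be an oriented torus in $U_v$. The tori at the two ends of $e$ are homologous in $U_e$, and we choose a chain $C_e$ between them.

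Construction \ref{construction:cycle} now yields a cycle $\gamma$ in $X_t$. It is the image of a cycle in $\mathcal T$, obtained by inserting the cylinders over the $T_v\frown w_e$, which become degenerate in $X_t$. The part of this cycle in $U_e$ is $-C_e\frown w_e$, with boundary $\sum_v\epsilon(e,v)T_v\frown w_e$, and $w_e$ represents $m_e$. So it corresponds to $\xi$ under \eqref{eqn:MV}, that is, $\gamma$ represents $J_t(\xi)$. By Proposition \ref{prop:product} and \eqref{eqn:NAperiod},
$$q_{J_t(\xi)}=\prod_vp_\Omega(F_v)=\cP(\xi).\qedhere$$
\end{proof}

\subsection{Example}
We illustrate Proposition \ref{prop:product} on the mirrors of toric CY manifolds studied in \cite{CCLT}. The outcome was anticipated there, and can also be extracted from \cite{RS}.

Let $X=\{xy=W(z)\}\subset\C^2\times(\C^\times)^{n-1}$ with $W=\sum_ic_iz^{b_i}$. Take the $c_i$ to be monomials in $t$ such that each term of $W$ dominates on some open region. The open sets $\{x\neq0\}$ and $\{y\ne0\}$ are algebraic tori, and $\Omega=d\log x\wedge d\log z_1\wedge\dots\wedge d\log z_{n-1}$. Let $T_i$ be a torus over the $i$-th region, and let $T_*$ be a further copy of one of them.

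Given a relation $\sum_id_i=0$, $\sum_id_ib_i=0$, join $T_*$ to $T_i$ by two edges. The first runs in $\{x\ne0\}$ with function $(xz^{-b_i})^{d_i}$, and the second in $\{y\neq0\}$ with function $y^{d_i}$. Then $F_*=1$ and $F_i=(Wz^{-b_i})^{d_i}$. We obtain an {\em integral} cycle $\gamma$ with
$$q_\gamma=\prod_i\left(c_ie^{A_i}\right)^{d_i},\qquad A_i=\CT\log\frac{W}{c_iz^{b_i}}.$$
Expanding the logarithm gives the hypergeometric series $A_i$ of the toric mirror map in \cite{CCLT}, where $e^{-A_i}$ is identified with a generating function of disk invariants.

\section{The volume form at a toric point}\label{sec:ring}

In this section we prove Theorem \ref{thm:darboux_intro}. We first show that the local functional $\langle-\rangle$ factors through the global group $H^n(\cO)$, and then lift it to Witt vectors.

\subsection{CY models}

\begin{setting}[CY models over $R$]\label{setting:model}
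Let $R\subset\C$ be a Noetherian subring. Let $\mathcal C$ be a smooth affine curve over $R$, with a function $t$ whose zero scheme is a section. Let $\cX\to\mathcal C$ be projective and flat, with Gorenstein fibers of dimension $n$, and let $\Omega$ be a generator of the relative dualizing sheaf. We assume that the central fiber $\cX_0=\{t=0\}$ has geometrically reduced and connected fibers over $R$, and that the complex fibers $X_t$ are normal for small $t\neq0$.
\end{setting}

\begin{defn}
An $R$-point $x$ of $\cX_0$ is a {\em toric point} if an affine \'etale neighborhood of $x$ admits an \'etale map to $\Spec R[S_P]$ over $R[t]$ which takes $x$ to the torus fixed section. Here $P$ is a polytope with integral vertices.
\end{defn}

For example $y_0\cdots y_n=t$ corresponds to the standard simplex. We fix a toric point $x$ and put $S=S_P$. The completion of $\cX$ along $x$ is $R[[S]]$, and over $\C$ the coordinates are convergent. Since $P$ has integral vertices, the interior of $S$ is $tS$, and $\eta$ generates the relative dualizing sheaf of $R[S]$ over $R[t]$. Thus
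$$\Omega=g\eta,\qquad g\in R[[S]]^\times,\qquad \varpi:=\CT(g)\in R[[t]]^\times .$$
In particular $\langle-\rangle$ is an $R[[t]]$-linear map $R[[S]]\to R[[t]]$.

We use two classical results. The first describes the local cohomology of $\Z[S]$ along the fixed section. It vanishes except in degree $n+1$, and
\begin{equation}\label{eqn:localcoh}
H^{n+1}_x(\Z[S])=\bigoplus_{y\in tS}\Z\,y^{-1},
\end{equation}
where a product of monomials is zero if it falls outside this basis. This is proved over any field in \cite[\S 6.3]{BH}. It follows over $\Z$ by universal coefficients, because each graded piece of the \v Cech complex is a finite complex of free abelian groups of finite rank.

The second is the residue theorem \cite[Theorem 0.6]{Lipman}, \cite[\S\S 10--11]{Kunz}. For each closed point $y$ of a normal complex variety $V$ of dimension $d$ there is a non-zero linear map $\mathrm{res}_y:H^d_y(V,\omega_V)\to\C$, and these maps are invariant under \'etale morphisms. If $V$ is projective, then $\mathrm{res}_y$ factors through $H^d(V,\omega_V)$.

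\subsection{A class in local cohomology}
Fix $l\geq1$. Put $A=R[t]/(t^l)$, let $\cX_l\subset\cX$ be defined by $t^l=0$, and write $\cO$ for its structure sheaf. Let $\widehat\cX_l:=\Spec R[[S]]/(t^l)$. For $k\ge1$ consider the sheaf of multiplicative groups
$$\cW_k:=1+s\,\cO[s]/(s^{k+1}),$$
that is, of truncated big Witt vectors. We denote the analogous sheaves on $\widehat\cX_l$ by the same symbols. There are exact sequences
\begin{equation}\label{eqn:Witt}
0\to\cO\to\cW_k\to\cW_{k-1}\to0,
\end{equation}
where $\cW_0=0$ and the first map is $f\mapsto1+fs^k$. For $j\leq k$ there are {\em ghost maps} $\mathrm{gh}_j:\cW_k\to\cO$. These are the homomorphisms defined by $-s\frac{d}{ds}\log a=\sum_j\mathrm{gh}_j(a)s^j$.

The morphism $\widehat\cX_l\to\cX_l$ is flat, and is an isomorphism on all infinitesimal neighborhoods of $x$. So it induces isomorphisms on $H^*_x(-,\cO)$. By \eqref{eqn:Witt} and the five lemma, it also induces isomorphisms on $H^*_x(-,\cW_k)$.

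Let $y_1,\dots,y_N\neq1$ generate $S$. The open sets $\{y_i\neq0\}$ cover $\widehat\cX_l\setminus x$. Let $\mathcal N$ be the simplicial complex of subsets $I$ for which $\prod_{i\in I}y_i$ is not in the interior of $S$. For $I\notin\mathcal N$ this product is divisible by $t$, so the corresponding intersection of open sets is empty.

Grade $\Z[S]/(t^l)$ by monomials. The part of its extended \v Cech complex spanned by the monomial $1$ is the augmented cochain complex of $\mathcal N$. The sequence
\begin{equation}\label{eqn:tl}
0\to\Z[S]\xrightarrow{\ t^l\ }\Z[S]\to\Z[S]/(t^l)\to0
\end{equation}
identifies $H^n_x(\Z[S]/(t^l))$ with the $t^l$-torsion in \eqref{eqn:localcoh}. It matches the graded piece just described with $\Z\,t^{-l}$. Hence there is an integral cocycle $(\theta_I)_{|I|=n}$ on $\mathcal N$ which corresponds to $t^{-l}$.

Let $\mathcal F$ be $\cO$ or $\cW_k$, written additively, and let $f\in\mathcal F(\widehat\cX_l)$. Then $(\theta_If)_{|I|=n}$ is a \v Cech $(n-1)$-cocycle on $\widehat\cX_l\setminus x$. Taking its boundary defines a homomorphism
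$$\Theta:\mathcal F(\widehat\cX_l)\to H^n_x(\widehat\cX_l,\mathcal F)\cong H^n_x(\cX_l,\mathcal F)\to H^n(\cX_l,\mathcal F).$$
It commutes with the maps in \eqref{eqn:Witt} and with the ghost maps. For $\mathcal F=\cO$ it is $A$-linear and compatible with base change in $R$, and the local class of $f$ corresponds to $f\,t^{-l}\in H^{n+1}_x(R[[S]])$.

\begin{lemma}\label{lem:generator}
The $A$-module $H^n(\cX_l,\cO)$ is generated by $\Theta(1)$.
\end{lemma}
\begin{proof}
The module is finitely generated, and its formation commutes with base change because the fibers have dimension $n$. By Nakayama's lemma it suffices to treat the fiber $V$ of $\cX_0$ over a residue field $\kappa$ of $R$, with $l=1$.

By \eqref{eqn:localcoh}, the element $t^{-1}$ is non-zero and is killed by the maximal ideal. Since $V$ is Cohen-Macaulay, the local class of $1$ therefore comes from a non-zero element of
$$\Ext^n_V(\kappa(x),\cO_V)=\mathrm{Hom}(\kappa(x),H^n_x(V,\cO_V)).$$
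The dualizing sheaf of $V$ is trivial. So the map $\Ext^n_V(\kappa(x),\cO_V)\to H^n(V,\cO_V)$ is Serre dual to the restriction $H^0(V,\cO_V)\to\kappa(x)$. This restriction is an isomorphism of one-dimensional spaces, as $V$ is geometrically reduced and connected. Thus $\Theta(1)$ spans $H^n(V,\cO_V)$.
\end{proof}

\begin{lemma}\label{lem:residue}
If $f\in R[[S]]$ and $\Theta(f)=0$, then $\langle f\rangle\equiv0\pmod{t^l}$.
\end{lemma}
\begin{proof}
Extend scalars to $\C$. Near its central fiber $X_0$, the total space is Cohen-Macaulay and regular in codimension one, so it is a normal variety. Choose a normal projective compactification $V$ of such a neighborhood.

Consider the connecting maps for multiplication by $t^l$, as in \eqref{eqn:tl}, with supports in $x$ and in $X_0$. They show that the class $f\,t^{-l}\in H^{n+1}_x(V,\cO_V)$ maps to zero in $H^{n+1}_{X_0}(V,\cO_V)$. Multiply it by $t^j\Omega\wedge dt$, which is a section of $\omega_V$ near $X_0$. The product maps to zero in $H^{n+1}(V,\omega_V)$, so the residue theorem gives
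$$\mathrm{res}_x\left(t^{j+1-l}fg\;\eta\wedge d\log t\right)=0,\qquad j=0,\dots,l-1.$$

By \'etale invariance we may compute this residue on $\Spec\C[S]$. There it is invariant under the torus of dimension $n+1$, so it vanishes on $y\,\eta\wedge d\log t$ for every monomial $y\neq1$. Being non-zero, it does not vanish on $\eta\wedge d\log t$. Hence the coefficient of $t^{l-1-j}$ in $\CT(fg)$ is zero for $0\le j<l$.
\end{proof}

\subsection{Lifting to Witt vectors}

\begin{prop}\label{prop:Witt}
For every $h\in R[[S]]$ we have
$$\exp\Big(-\sum_{j\geq1}\langle h^j\rangle\frac{s^j}{j}\Big)\in R[[t,s]].$$
\end{prop}
\begin{proof}
We claim that $\Theta$ maps the subgroup $\cW_k(A)$ of constant sections onto $H^n(\cX_l,\cW_k)$. This is trivial for $k=0$. Given a class for $\cW_k$, we may by induction subtract an element of $\Theta(\cW_k(A))$ so that its image in $H^n(\cX_l,\cW_{k-1})$ vanishes. By \eqref{eqn:Witt} the difference comes from $H^n(\cX_l,\cO)$, which equals $\Theta(A)$ by Lemma \ref{lem:generator}. This proves the claim.

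So there is $a\in\cW_k(A)$ with $\Theta(1-sh)=\Theta(a)$. Applying the ghost maps gives $\Theta(h^j)=\Theta(\mathrm{gh}_j(a))$ for $j\leq k$. By Lemma \ref{lem:residue}, $\langle h^j\rangle\equiv\mathrm{gh}_j(a)\pmod{t^l}$. Hence the exponential in the statement is congruent to $a$ modulo $(t^l,s^{k+1})$, and $a$ has coefficients in $R$. As $k$ and $l$ are arbitrary, the proposition follows.
\end{proof}

\subsection{Logarithmic coordinates}

\begin{thm}\label{thm:darboux}
There is a coordinate change $\alpha$ over $R$ with $\alpha^*\Omega=\varpi\,\eta$.
\end{thm}
\begin{proof}
Grade $S$ by the degree at a rational point of $P^\circ$. The degrees form a discrete set, and each is attained by finitely many monomials. Suppose that after a coordinate change over $R$ we have
$$\Omega=\varpi\,G\,\eta,\qquad G=1+(\text{terms of degree}\geq d),\qquad d>0.$$
This holds initially with $d$ the least positive degree. By Lemma \ref{lem:invariance} we have $\CT(G)=1$ and $\langle h\rangle=\CT(hG)$ in the new coordinates. Write $G=\sum_mG_m(t)z^m$.

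Let $c\,t^az^m$ be a term of $G$ of degree $d$. Then $m\neq0$, so $m=im'$ with $m'$ primitive and $i\geq1$. We show that $c/i\in R$. Choose $b$ with $h:=t^bz^{-m'}\in S$. Then $\langle h^j\rangle=t^{jb}G_{jm'}$. Substituting $s=t^{-b}z^{m'}$ in Proposition \ref{prop:Witt} shows that
$$\exp\Big(-\sum_{j\geq1}\frac1jG_{jm'}z^{jm'}\Big)\in\C[[S]]$$
has coefficients in $R$. The exponent has no terms of degree less than $d$, so the coefficient of $t^az^m$ in this series is $-c/i$.

Choose $w\in\Z^n$ with $m'\cdot w=1$, and consider the coordinate change over $R$
$$z_j\mapsto z_j\Big(1-\frac ci\,t^az^m\Big)^{w_j}.$$
Since $m\cdot w=i$, it multiplies $\eta$ by $1-c\,t^az^m$, up to terms of degree at least $2d$. It changes $G$ only in degrees at least $2d$. So it removes the term $c\,t^az^m$ and affects no other term of degree at most $d$.

Repeating this removes all terms of degree $d$, and we pass to the next degree. The successive coordinate changes tend to the identity, so their composite converges.
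\end{proof}

\begin{corollary}\label{cor:pOmega}
For every polytope $Q\subset P$ we have $p_\Omega(\cG_Q(R))\subset R((t))^\times$.
\end{corollary}
\begin{proof}
The coordinate change of Theorem \ref{thm:darboux} extends to $R[[S_Q]]$, so we may assume that $\langle-\rangle=\CT$. By induction on the degree, an element of $1+\fm_Q$ with coefficients in $R$ is a convergent product of factors $1-c\,t^az^m$ with $c\in R$. The value of $p_\Omega$ on such a factor is $1$ if $m\neq0$, and $1-c\,t^a$ if $m=0$.
\end{proof}

\begin{remark}
The existence of a global model is essential. For $R=\Z$, $P=[0,1]$ and the local form $(1+z^2)\,d\log z$, the series of Proposition \ref{prop:Witt} with $h=t/z$ is $\exp(-t^2s^2/2)$.
\end{remark}

\section{Integrality of mirror maps}\label{sec:integrality}

By Proposition \ref{prop:product} and Corollary \ref{cor:pOmega}, a canonical coordinate is integral as soon as its cycle can be described by functions over $R$, with all vertices placed at toric points. In this section we find such descriptions in two situations.

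\subsection{Minimal models}
Let $X$ be a smooth projective maximally degenerate CY variety over $K$, with a projective good minimal dlt model whose central fiber is reduced. The essential skeleton of $X$ is the dual complex of the model. Its maximal cells correspond to the $0$-dimensional strata of the central fiber, and its walls to the $1$-dimensional strata. Let $B$ be the complement of the faces of codimension at least $2$. By \cite[Theorem 6.1]{NXY}, the retraction of $X^\an$ onto the skeleton is an affinoid torus fibration over the connected manifold $B$.

Over an open maximal cell, the toric coordinates at the corresponding point give a chart. The coefficient of $\Omega$ has slope $0$ there, and hence everywhere. So for a family over $\Km$ we are in Setting \ref{setting:fibration}.

\begin{setting}\label{setting:minimal}
Let $\cX$ be a CY model over $R$ whose base change to $\C[[t]]$ is a minimal model as above. We assume that each $0$-dimensional stratum comes from a toric point of $\cX$. We also assume that each $1$-dimensional stratum comes from a closed subscheme $\Sigma\cong\PP^1_R$ through two of these points, near which $\cX$ is smooth over $R$ and $\cX_0$ is a relative simple normal crossing divisor.
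\end{setting}

\begin{thm}\label{thm:minimal}
In Setting \ref{setting:minimal}, for every $\xi\in H_1(B,\MM)$ we have
$$q_{J_t(\xi)}=\cP(\xi)\in R((t))^\times.$$
\end{thm}
\begin{proof}
The equality is Theorem \ref{thm:KS}. The manifold $B$ retracts onto the dual graph of its cell decomposition, so $\xi$ is represented by a graph whose edges cross the walls. Consider one wall, with stratum $\Sigma$, and with adjacent cells $P_1,P_2$ corresponding to toric points $x_1,x_2$.

Following \cite{NXY}, we first make the normal bundle of $\Sigma$ negative. Blow up $x_1$, then the point over $x_1$ on the strict transform of $\Sigma$, and so on. The normal bundle is a sum of line bundles, and each step lowers all their degrees by one. So after finitely many steps the strict transform $\Sigma'$ satisfies
\begin{equation}\label{eqn:vanishing}
H^1(\Sigma',\mathrm{Sym}^kN_{\Sigma'}^\vee)=0\quad\text{for all }k\geq0.
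\end{equation}
These blow-ups are toric at $x_1$, and they subdivide $P_1$ without changing the retraction. The completions at the two ends of $\Sigma'$ are $R[[S_{Q_1}]]$ and $R[[S_{Q_2}]]$, where $Q_1\subset P_1$ is a simplex adjacent to the wall and $Q_2=P_2$. Over $\C$, the generic fiber of the formal neighborhood of $\Sigma'$ is the preimage of the interior of $Q_1\cup Q_2$.

Let $m$ be any slope on $Q_1$. The divisor of $z^m$ is a combination of the $n+1$ components of the central fiber through the first end of $\Sigma'$. The remaining component through the second end meets $\Sigma'$ transversally. Adding a multiple of it, we get a divisor $D$ of degree zero on $\Sigma'$. The restriction of $\cO(-D)$ to $\Sigma'\cong\PP^1_R$ is pulled back from $R$ and is trivial along the first end, so it is trivial. By \eqref{eqn:vanishing}, a trivialization extends to the formal neighborhood of $\Sigma'$.

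This gives a formal function $f$ over $R$ with divisor $D$. It is invertible over the interior of $Q_1\cup Q_2$ and has slope $m$ on $Q_1$. In each $R[[S_{Q_i}]][1/t]$ it is a monomial times a unit of $R[[S_{Q_i}]]$.

Now divide each edge of the graph into three, placing the new vertices in $Q_1^\circ$ and $Q_2^\circ$. On the middle part use the function $f$ of the required slope. On the outer parts use monomials in the toric coordinates at $x_1$ and $x_2$. At every vertex, the function $F_v$ of \eqref{eqn:NAperiod} lies in $\cG_Q(R)$ for a polytope $Q$ contained in the cell of a toric point. The theorem follows from Corollary \ref{cor:pOmega}.
\end{proof}

\subsection{Toric degenerations}
Here the total space is usually singular along the one-dimensional strata, and we let the cycles pass through the interiors of the components instead.

\begin{setting}\label{setting:toric}
Let $\cX$ be a CY model over $R$ with a relatively ample line bundle $L$. We assume that each irreducible component $V$ of $\cX_0$ is a toric variety over $R$, that $L|_V$ is a toric line bundle, and that the open torus $V^\circ$ is open in $\cX_0$.

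We also assume that each torus fixed point $x\in V$ is a toric point of $\cX$, compatibly with $V$ in the following sense. The completion of $V$ at $x$ is the branch spanned by the monomials of degree $0$ at some vertex $u_V$ of the polytope $P_x$. Moreover these monomials agree, up to units, with the characters of $V$ that are regular at $x$.
\end{setting}

The last condition identifies the character lattice $M_V$ of $V$ with the lattice $M_x=\Z^n$ of slopes at $x$. A {\em tropical cycle} $\xi$ is a finite connected collection of edges $(x,V,x';m)$, where $x,x'\in V$ are fixed points and $m\in M_V$. We require that at each $x$ the sum of the incoming slopes equals the sum of the outgoing slopes in $M_x$.

For small $t$, the Milnor fiber at $x$ is a homotopy torus. So is the part of $X_t$ near a large compact subset of $V^\circ$, because $\cX$ is smooth over $\mathcal C$ along $V^\circ$. Gluing these pieces along the edges of $\xi$ gives a homotopy torus bundle over a graph, mapping to the smooth locus of $X_t$. As in \eqref{eqn:MV}, $\xi$ lifts to a class $\gamma_\xi$, unique modulo $[T]$. These are cycles of the kind considered in \cite{RS}.

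\begin{thm}\label{thm:toric}
In Setting \ref{setting:toric} we have $q_{\gamma_\xi}\in R((t))^\times$ for every tropical cycle $\xi$.
\end{thm}
\begin{proof}
Fix an edge $(x,V,x';m)$. For large $k$ there are two monomial sections of $L^k|_V$ whose ratio is the character $m$. By Serre vanishing they extend to sections $\sigma,\sigma'$ of $L^k$ on $\cX$. Put $f=\sigma/\sigma'$.

We examine $f$ at $x$. The ideal of $V$ in $R[[S_{P_x}]]$ is generated by finitely many monomials $y_i$ of positive degree at $u_V$. In a local trivialization of $L$,
$$\sigma=y\,b_0+\sum_iy_ib_i,$$
where $y$ is a monomial of degree $0$ at $u_V$, the $b_i$ lie in $R[[S_{P_x}]]$, and $b_0$ is a unit. Let
$$Q:=u_V+\varepsilon(P_x-u_V)$$
with $\varepsilon>0$ rational and small. Then each $y_i/y$ has positive degree on $Q$, so $\sigma/y\in R[[S_Q]]^\times$. The same applies to $\sigma'$, and therefore $f\in z^m\cG_Q(R)$. These series are convergent, because divisibility of holomorphic germs can be tested in the completion. In the same way we get a polytope $Q'\subset P_{x'}$ with $f\in z^m\cG_{Q'}(R)$.

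Next we connect the tori over $Q^\circ$ and $Q'^\circ$ inside $\{\sigma\sigma'\neq0\}$. The function $\sigma/y$ and its analogue for $\sigma'$ are holomorphic units on a neighborhood of the fixed point of $\Spec\C[S_Q]$. Since $Q$ and $P_x$ have the same tangent cone at $u_V$, this neighborhood contains a compact torus $T^0\subset V^\circ$. It generates $H_n(V^\circ;\Z)$, as $M_V\cong M_x$. By changing the radii, we can move a torus $T_{u,t}$ with $u\in Q^\circ$ inside $\{\sigma\sigma'\ne0\}$ to a torus which tends to $T^0$ as $t\to0$.

The tori $T^0$ obtained from $x$ and $x'$, suitably oriented, bound a compact chain in $V^\circ$. Along $V^\circ$ the family is smooth and $\sigma\sigma'$ does not vanish, so this chain deforms into $X_t\cap\{\sigma\sigma'\neq0\}$. This gives the required connection. We orient all the tori so that their periods $\int\Omega$, which are non-zero and agree up to sign, are equal.

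Now replace the edge by three edges, through new vertices in $Q^\circ$ and $Q'^\circ$. The outer edges run in the toric charts at $x$ and $x'$ and carry the monomials of slope $m$. The middle edge carries $f$ and the chain just constructed. As in the proof of Theorem \ref{thm:KS}, Construction \ref{construction:cycle} produces a representative of $\gamma_\xi$. At the old vertices $F_v=1$, and at the new ones $F_v$ lies in $\cG_Q(R)$ or $\cG_{Q'}(R)$. We conclude by Proposition \ref{prop:product} and Corollary \ref{cor:pOmega}.
\end{proof}

\subsection{Examples}\label{sec:examples}
\noindent{(1)} Let $N=n+2$, and let $\cX\subset\PP^{N-1}$ be the pencil
$$x_1\cdots x_N=t\,W(x),$$
where $W$ has degree $N$ and coefficients in $R$, and the coefficient of each $x_i^N$ is a unit. Near $t=0$ this is a CY model. Its reduction modulo a prime may have only singular fibers. At the $i$-th coordinate point the equation is $\prod_{j\neq i}y_j=tW_i(y)$, with $y_j=x_j/x_i$ and $W_i=W/x_i^N$ a unit. So these points are toric.

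For $i<j$, join the $i$-th point to the $j$-th through a component $\{x_k=0\}$ with $k\neq i,j$, using the function $x_i/x_j$. The product of the functions at the $i$-th point is $\prod_{j\neq i}y_j=tW_i$. The canonical coordinate of this cycle is therefore
$$q=t^N\prod_{i=1}^Np_\Omega(W_i),$$
and each factor $p_\Omega(W_i)$ lies in $R[[t]]^\times$.

Take $R=\Z$ and $W=\sum x_i^N$. Expanding the Poincar\'e residue shows that $\varpi\langle h\rangle$ is the sum over $k$ of $t^k$ times the coefficient of $\prod_{j\neq i}y_j^k$ in $hW_i^k$. With $h=\log W_i$ and $H_k=1+\dots+1/k$, this gives
\begin{gather*}
\varpi=\sum_{k\geq0}\frac{(Nk)!}{k!^N}t^{Nk},\\
p_\Omega(W_i)=\exp\Big(\frac1\varpi\sum_{k\geq1}\frac{(Nk)!}{k!^N}(H_{Nk}-H_k)t^{Nk}\Big).
\end{gather*}
Thus $q$ is the classical mirror map. We recover the theorem of Krattenthaler and Rivoal \cite{KR} that its $N$-th root has integer coefficients, without any hypergeometric congruences.

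\noindent{(2)} Let $\cX_0$ be the Stanley-Reisner scheme of a triangulated $n$-sphere. Over every field it is reduced, connected and Gorenstein with trivial dualizing sheaf, and its components are projective spaces. It is usually not a complete intersection. Theorem \ref{thm:toric} applies to every embedded CY model with this central fiber which is toric at the coordinate points, in the sense of Setting \ref{setting:toric}. No formula for the periods, and no Picard-Fuchs equation, is needed.

\appendix
\section{Convergent charts}\label{app:convergent}

We prove the two statements used in Section \ref{sec:lifting}. We work in Setting \ref{setting:fibration}.

We use Artin's approximation theorem \cite{Artin} in the following form. Let $A$ be an analytic local $\C$-algebra, and consider finitely many equations which are polynomials over $A$, or convergent power series over $A$ in unknowns from the maximal ideal. Then any solution in the completion of $A$ is congruent, modulo any prescribed power of the maximal ideal, to a solution in $A$.

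By Jouanolou's device \cite{Jouanolou} there is an affine $\Km$-variety $\widetilde X\subset\mathbb A^d$ with a morphism $\widetilde X\to X$ which is a torsor under a vector bundle. Any map to $X$ from an affine scheme lifts to $\widetilde X$, and by Tate's acyclicity theorem so does any map from an affinoid space. Such a map is therefore described by $d$ functions satisfying the equations of $\widetilde X$.

\begin{prop}\label{prop:charts}
Every point of $B$ lies in a chart which is convergent on a polytope containing that point in its interior.
\end{prop}
\begin{proof}
Take any chart $\phi$, defined on $\trop^{-1}(O)$, and polytopes $P'\subset P^\circ\subset P\subset O$ with the given point in $P'^\circ$. The restriction of $\phi$ to the affinoid $\trop^{-1}(P)$ lifts to $\widetilde X$. The lift is given by $d$ elements of $t^{-b}\C[[S_P]]$ for some $b$. Their numerators solve polynomial equations with coefficients in $\C\{t\}\subset\C\{S_P\}$.

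By Artin's theorem there are convergent solutions which agree with them modulo $\fm_P^k$, for every $k$. These define maps $\phi_k:\trop^{-1}(P^\circ)\to X^\an$. On the compact set $E:=\trop^{-1}(P')$, the norms of the elements of $\fm_P^k$ tend uniformly to zero as $k\to\infty$. So the coordinates of the lifts of $\phi_k$ converge uniformly on $E$ to those of the lift of $\phi$.

Regard $z_1,\dots,z_n$ as functions on the open image of $\phi$, and let $z_j',z_j''$ be their pull-backs by the two projections of $(X\times X)^\an$. The conditions that both projections lie in the image of $\phi$ and that $|z_j'/z_j''-1|<1$ for all $j$ define an open neighborhood of $(\phi,\phi)(E)$. The topology of $(\widetilde X\times\widetilde X)^\an$ is generated by the absolute values of polynomials. By compactness, $(\phi_k,\phi)(E)$ lies in this neighborhood for large $k$.

Hence $\phi_k=\phi\circ\alpha$ on $E$, where $\alpha^*z_j=z_j(1+h_j)$ with $|h_j|<1$. Such a map $\alpha$ commutes with $\trop$, and it is an automorphism of $E$ by successive approximation. So $\phi_k$ restricts to a chart of $\rho$ over $P'^\circ$, and it is convergent on $P'$.
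\end{proof}

\begin{prop}\label{prop:transition}
Let $\phi_1,\phi_2$ be charts which are convergent near a point of $B$. Then on a small polytope $Q$ around that point, the series $h_j$ in the transition map \eqref{eqn:transition} are convergent.
\end{prop}
\begin{proof}
Monomial substitutions $z_j\mapsto c_jt^{a_j}z^{m_j}$ preserve convergence. We may therefore assume that both charts are convergent on $Q$, and that $\phi_2=\phi_1\circ\alpha$ with $\alpha^*z_j=z_j(1+h_j)$ and $h_j\in\fm_Q$.

The torus acts holomorphically on $\Spec\C[S_Q]$ and fixes its distinguished point. So the substitution $z_j\mapsto z_j(1+\zeta_j)$ turns an element of $\C\{S_Q\}$ into a convergent power series in $\zeta_1,\dots,\zeta_n$ over $\C\{S_Q\}$. Lift both charts to $\widetilde X$. The closed subvariety $\widetilde X\times_X\widetilde X$ of $\widetilde X\times\widetilde X$ is cut out by finitely many polynomials. After clearing powers of $t$, the condition
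$$\phi_1\big(z_1(1+\zeta_1),\dots,z_n(1+\zeta_n)\big)=\phi_2(z_1,\dots,z_n)$$
thus becomes a finite system of analytic equations for $\zeta$ over $\C\{S_Q\}$.

This system has the formal solution $\zeta=h$. By Artin's theorem it has a convergent solution $\zeta=h'$ with $h'_j\in\fm_Q$. Both solutions define maps from $\trop^{-1}(Q^\circ)$ to itself, and their composites with the open immersion $\phi_1$ agree. Hence $h=h'$.
\end{proof}

\end{document}
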